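\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\title[Closed geodesics and convex boundaries]{Infinitely many closed geodesics on manifolds with convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a compact connected Riemannian manifold with strictly convex boundary and residually finite fundamental group has infinitely many geometrically distinct closed geodesics, unless it is homotopy equivalent to a point or a circle. Both exceptions occur, and the closed geodesics may be degenerate. In particular, a simply connected asymptotically conical or conformally compact manifold is contractible or has infinitely many closed geodesics.
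For closed manifolds the corresponding theorem was recently deduced from a filling estimate in the loop space. That estimate is proved by cutting loops with the Thom class of the diagonal, an operation which vanishes in homology when there is a boundary. We derive the estimate instead from a finiteness property of the length-filtered chain algebra of based loops. We then combine it with equivariant comparisons between a length level and its multiples.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem and the role of the boundary}

This paper studies the number of closed geodesics on Riemannian manifolds that are not closed. Closed geodesics are nonconstant, and two of them are \emph{geometrically distinct} if their images differ.

For closed manifolds, the existence theorem of Lyusternik and Fet \cite{LF} was followed by the criterion of Gromoll and Meyer \cite{GM}: unbounded Betti numbers of the free loop space force infinitely many closed geodesics. Vigu\'e-Poirrier and Sullivan \cite{VS} verified the criterion for simply connected spaces whose rational cohomology needs two generators. Bangert \cite{Ba} and Franks \cite{Fr} treated the two-sphere. The remaining simply connected cases were settled in 2026: spheres by OpenAI \cite{OA}, projective spaces by Chen, Deng and Zhang \cite{CDZ1}, and the general case by Wang \cite{Wa} and by Chen, Deng and Zhang \cite{CDZ2}.

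On an open manifold, topology alone forces nothing. The complete metric $dr^2+e^{2r}g$ on $\mathbb R\times S^k$ has no closed geodesic. The classical remedy is convexity, which keeps a shrinking curve from escaping. Thorbergsson \cite{Th} used it to produce one closed geodesic. Under other conditions at infinity, Benci and Giannoni \cite{BG} proved existence, and Asselle and Mazzucchelli \cite{AM} extended the Gromoll--Meyer criterion. That criterion is silent on manifolds homotopy equivalent to a sphere or a projective space, such as $\mathbb R\times S^k$, the cotangent bundle of a sphere, or a line bundle over $\mathbb CP^m$.

\subsection{Statement of the results}

A boundary is \emph{strictly convex} if its second fundamental form is definite, with the same sign as for a Euclidean ball. We allow it to be empty.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected smooth Riemannian manifold with strictly convex boundary, and suppose that $\pi_1(M)$ is residually finite. If $M$ is not homotopy equivalent to a point or a circle, then it has infinitely many geometrically distinct closed geodesics.
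\end{theorem}

Both exceptions are needed. A Euclidean ball has no closed geodesic, and a tube around the core of a hyperbolic cylinder has exactly one. For finite fundamental group the theorem says that only contractible manifolds can have finitely many closed geodesics. We do not remove the assumption on $\pi_1$; without it the problem is open even for closed manifolds.

\begin{corollary}\label{cor:open}
Let $X$ be a complete connected Riemannian manifold with residually finite fundamental group. Suppose that some smooth proper function $f\colon X\to[0,\infty)$ has positive definite Hessian outside a compact set. Then $X$ has infinitely many geometrically distinct closed geodesics, or is homotopy equivalent to a point or a circle.
\end{corollary}

Such a function exists on asymptotically Euclidean, ALE and asymptotically conical manifolds (the squared radius) and on conformally compact manifolds (the reciprocal of a defining function).

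\subsection{Relation to the closed case}

The case $\partial M=\varnothing$ of Theorem~\ref{thm:main} is known, by \cite{Wa,CDZ2} together with \cite{BH,BCEL}. The general case does not follow from it by doubling or capping, since the closed geodesics so obtained need not lie in $M$.

The proofs for closed manifolds rest on two estimates. The first is the resonance theorem, due for spheres to Hingston and Rademacher \cite{HR}. The second is a filling bound independent of the degree \cite{OA,CDZ1}. In \cite{CDZ1,Wa} both come from string topology operations defined by the Thom class of the diagonal. Its degree is $\dim M$, and a manifold with nonempty boundary has no cohomology in that degree, with any coefficients. Moreover, $M$ can have the homotopy type of any finite complex, so it need not be equivalent to a closed manifold even rationally. Our main step is an algebraic proof of the two estimates which uses no intersection theory.

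Two further points are specific to the present setting. The argument of \cite{Wa,CDZ2} does not apply to rational $2$- and $3$-spheres. When closed and simply connected these are standard spheres, but with boundary they may have any dimension and arbitrary torsion. A noncontractible simply connected manifold with boundary may also be rationally acyclic.

\subsection{Loop spaces and their symmetries}

Regard $M$ as a domain in a closed Riemannian manifold $\widehat M$, and let $M^\circ$ be its interior. By strict convexity there is $\delta_0>0$ such that two points of $M$ at distance less than $\delta_0$ in $\widehat M$ are joined by a unique shortest segment, and this segment lies in $M$. It lies in $M^\circ$ if its endpoints do. No closed geodesic in $M$ touches $\partial M$.

Put $\Lambda=H^1(\mathbb R/\Z,M^\circ)$ and $\ev(\gamma)=\gamma(0)$. We write $\ell$ for length and set
\[
 \Lambda_a=\Bigl\{\gamma\in\Lambda:\Bigl(\int_0^1|\dot\gamma|^2\Bigr)^{1/2}<a\Bigr\},\qquad \Lambda_\infty=\Lambda .
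\]
A level $a>0$ is \emph{regular} if it is not the length of a closed geodesic. We identify $M^\circ$ with the constant loops and fix $o\in M^\circ$.

The group $G=O(2)$ acts on $\Lambda$. Let $\rho$ be reversal, $\tau$ rotation by one half, $R=\langle\rho\rangle$ and $K=\langle\rho,\tau\rangle$. The fixed set of the rotation subgroup $C_p$ in $\Lambda_{pa}$ is identified with $\Lambda_a$ by iteration. We write $H^*(BS^1)=\Z[U]$ and $H^*(BG;\F_2)=\F_2[w,U]$, with $|w|=1$ and $|U|=2$. Then $H^*(BK;\F_2)=\F_2[v,w]$ and $U=v(v+w)$.

We call $M$ \emph{monogenic over a field $\kk$} if it is simply connected and
\begin{equation}\label{eq:mono}
 H^*(M;\kk)=\kk[x]/(x^{m+1}),\qquad |x|=d\ge2,\quad m\ge1,
\end{equation}
with $m=1$ when $d$ is odd. In that case we put $n=md$ and $\nu=n+d-2$. The number $n$ may be much smaller than $\dim M$.

\subsection{Outline of the proof}

\emph{Length estimates.} The chain algebra $A$ of based loops has a finite free resolution as a bimodule over itself. In Section~\ref{sec:length} we show that every such resolution respects length up to an additive constant. For a monogenic manifold there is an explicit resolution with $m+1$ generators. The cut operation, and the homotopy that undoes it, can then be written as formulas in that resolution.

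\emph{Equivariant comparison.} Section~\ref{sec:morse} collects the Morse theory, and Section~\ref{sec:global} the global equivariant classes. In Section~\ref{sec:contra} we assume that there are finitely many closed geodesics. The number of cohomology classes of a sublevel set that do not extend to $\Lambda$ is then bounded. A suitable count of them cannot decrease when the level is multiplied by a prime $p$, so it is constant on long intervals. This contradicts the symmetry under reversal. We use a large $p$ when $n\ge4$, and $p=2$ for the two- and three-sphere.

\emph{Reduction.} Section~\ref{sec:proof} treats torsion and the fundamental group.

\medskip\noindent\textbf{Sources.}
The scheme of cutting a cycle to low degree, filling it and restoring it is that of \cite{OA} and \cite[Section~2]{CDZ1}. Our Lemma~\ref{lem:cut} is an algebraic counterpart of the geometric cut square in the latter paper. The trace argument of Section~\ref{sec:trace} is from \cite{CDZ2}; see also \cite{Wa}. The doubling argument of Section~\ref{sec:double} is from \cite{OA,CDZ1}; we shorten it by truncating the Borel construction. Both arguments are stated there for closed manifolds, so we give the proofs. From \cite{CDZ1} we quote a reparametrization lemma and a computation for the loop spaces of $S^2$ and $S^3$. From the preprint \cite{DX} we quote one theorem on finite complexes, and we adapt its treatment of torsion in $\pi_2$.

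\section{Length estimates from finite resolutions}\label{sec:length}

The goal of this section is the following theorem. It makes no assumption on the number of closed geodesics. All chains have coefficients in $\kk$, and $C$ denotes constants independent of degrees and levels.

\begin{theorem}\label{thm:linear}
Let $M$ be monogenic over $\kk$. There are $\lambda,C>0$ such that, for all $j$ and $a$, the map $H_j(\Lambda_a)\to H_j(\Lambda)$
\begin{enumerate}
\item is zero if $a\le\lambda j-C$;
\item is onto if $a\ge\lambda j+C$;
\item has a kernel that maps to zero in $H_j(\Lambda_{a+C})$.
\end{enumerate}
If some nonzero class of degree $\nu$ on the based loop space is represented by loops of length less than $\ell_0$, then $\lambda\nu\le\ell_0$.
\end{theorem}

\subsection{Filtered complexes up to a bounded error}

A \emph{filtered complex} is a chain complex $N$ with an increasing family of subcomplexes $N_a$, $a\in\mathbb R$, whose union is $N$. A linear map $f\colon N\to N'$ is \emph{bounded} if $f(N_a)\subset N'_{a+C}$ for some $C$ and all $a$. The cone of a bounded chain map is filtered by $N'_{a+C}\oplus N_a$. Nothing below depends on the choice of $C$.

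Call $N$ \emph{negligible} if, for some $C$, every map $H_*(N_a)\to H_*(N_{a+C})$ is zero. A bounded chain map with negligible cone is an \emph{equivalence}. An equivalence is a quasi-isomorphism. A homotopy equivalence given by bounded maps and bounded homotopies is an equivalence.

We shall use one observation repeatedly. Suppose that $L'_a\to L_a\to L''_a$ is exact, naturally in $a$. Then
\begin{equation}\label{eq:chase}
 \begin{gathered}
 \text{if $L''_a\to L''_{a+C}$ and $L'_{a+C}\to L'_{a+2C}$ vanish,}\\
 \text{so does $L_a\to L_{a+2C}$.}
 \end{gathered}
\end{equation}
Hence if two of $N$, $N'$, $\cone(f)$ are negligible, so is the third. In particular, equivalences can be composed.

Call $N$ \emph{$\lambda$-linear} if the maps $H_j(N_a)\to H_j(N)$ have the three properties of Theorem~\ref{thm:linear}.

\begin{lemma}\label{lem:linear}
Let $f\colon N\to N'$ be a bounded chain map. If two of $N$, $N'$, $\cone(f)$ are $\lambda$-linear, so is the third. In particular, equivalences preserve $\lambda$-linearity.
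\end{lemma}
\begin{proof}
We claim that $N$ is $\lambda$-linear exactly when, for some $C$,
\begin{equation}\label{eq:two}
 \begin{aligned}
 H_j(N_a)&\to H_j(N_{a+C})&&\text{is zero for }a\le\lambda j-C,\\
 H_j(N/N_a)&\to H_j(N/N_{a+C})&&\text{is zero for }a\ge\lambda j+C.
 \end{aligned}
\end{equation}
Properties (1) and (3) give the first line. For the second, let $z$ be a $j$-chain with $dz\in N_a$. By (3), $dz=dz'$ with $z'\in N_{a+C}$, and by (2) the cycle $z-z'$ is homologous to one in $N_a$.

Conversely, the two lines give (1) and (2), after enlarging $C$. They give (3) when $a\le\lambda j-C$ and when $a\ge\lambda(j+1)+C$. Any other level is a bounded distance below the latter range, so (3) holds in general.

Each line of \eqref{eq:two} passes through long exact sequences by \eqref{eq:chase}. Negligible complexes are $\lambda$-linear for every $\lambda$.
\end{proof}

\subsection{Finite resolutions of the loop algebra}

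Let $\cR$ be a filtered differential graded algebra, so that $\cR_a\cR_b\subset\cR_{a+b}$. Modules are differential graded and filtered in the same sense. A module is \emph{finite} if it has a homogeneous basis $e_1,\dots,e_s$ with $de_i\in\sum_{j<i}\cR e_j$. We filter it by $\bigoplus_i\cR_{a-a_i}e_i$, where the $a_i$ increase fast enough for these to be subcomplexes.

Every $\cR$-linear map from a finite module to a filtered module is bounded, because it is determined by finitely many elements. This is the source of all the uniform constants below.

Call a module $N$ \emph{tame} if there is an $\cR$-linear equivalence $F\to N$ with $F$ finite.

\begin{lemma}\label{lem:tame}
Let $f\colon N\to N'$ be a bounded $\cR$-linear chain map between tame modules. Then $\cone(f)$ is tame. If $f$ is a quasi-isomorphism, it is an equivalence.
\end{lemma}
\begin{proof}
Choose equivalences $\phi\colon F\to N$ and $\phi'\colon F'\to N'$ from finite modules. Since $\phi'$ is a quasi-isomorphism, induction over the basis of $F$ gives an $\cR$-linear chain map $g\colon F\to F'$ and an $\cR$-linear homotopy from $\phi'g$ to $f\phi$. Both are bounded. They define an $\cR$-linear map $\cone(g)\to\cone(f)$. Its cone is the cone of a bounded map $\cone(\phi)\to\cone(\phi')$, and so is negligible. As $\cone(g)$ is finite, $\cone(f)$ is tame.

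If $f$ is a quasi-isomorphism, then $\cone(g)$ is finite and acyclic. Induction over its basis gives an $\cR$-linear contraction, which is bounded. Thus $\cone(g)$ and $\cone(f)$ are negligible.
\end{proof}

We use Moore paths: $H^1$ maps $[0,T]\to M^\circ$ with $T\ge0$, topologized by $T$ and by the $H^1$ topology after constant extension. Concatenation is continuous and associative, and length is continuous and additive. Let $\Omega$ be the monoid of Moore loops at $o$. Let $A=C_*(\Omega)$ be its algebra of normalized singular chains, with the filtration $A_a=C_*(\{\ell<a\})$ and the augmentation $\varepsilon$. Give $\kk$ the filtration of the chains on the constant loop.

Tensor products are filtered by adding levels. The shuffle map from $(A\otimes A)_a$ to the chains on $\{\ell(\alpha)+\ell(\beta)<a\}\subset\Omega\times\Omega$ is a quasi-isomorphism. Indeed, this set is the union of the open boxes $\{\ell<b\}\times\{\ell<a-b\}$. For finitely many boxes, ordered by $b$, the assertion follows from the Eilenberg--Zilber theorem and Mayer--Vietoris induction. One then takes the direct limit.

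\begin{proposition}\label{prop:smooth}
The algebra $A$ is tame as an $A$-bimodule, and $\kk$ is tame as a right $A$-module.
\end{proposition}
\begin{proof}
Let $\mathcal P$ be the space of pairs $(\alpha,\beta)$, where $\alpha$ runs from $o$ to a marked point and $\beta$ runs from that point back to $o$. Filter it by total length. The monoid $\Omega$ acts on both sides, and concatenation $\mathcal P\to\Omega$ respects the actions. Sliding the marked point to the start of the loop shows that it induces an equivalence. It is therefore enough to prove that $C_*(\mathcal P)$ is tame.

Call a nonempty set \emph{small} if it is the intersection of $M^\circ$ with one or more (finitely many) convex open balls of $\widehat M$ of diameter less than $\delta_0$. Small sets are convex, and finitely many of them cover $M^\circ$. Let $\mathcal P_V$ be the part of $\mathcal P$ with marked point in $V$.

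For small $V$, choose a path $\sigma$ from $o$ to a point $q\in V$. The map
\[
 \Omega\times\Omega\to\mathcal P_V,\qquad(\alpha,\beta)\mapsto(\alpha\sigma,\bar\sigma\beta),
\]
respects both actions; a bar denotes the reversed path. A homotopy inverse joins the marked point to $q$ by the segment in $V$, and then to $o$ by $\bar\sigma$. The two homotopies retract paths traversed back and forth, keeping the marked point in $V$. All of these add a bounded length. Thus $A\otimes A\to C_*(\mathcal P_V)$ is an equivalence of bimodules, and $C_*(\mathcal P_V)$ is tame.

For open sets $V,V'$, the natural bimodule map
\[
 \cone\bigl(C_*(\mathcal P_{V\cap V'})\to C_*(\mathcal P_V)\oplus C_*(\mathcal P_{V'})\bigr)\longrightarrow C_*(\mathcal P_{V\cup V'})
\]
is a quasi-isomorphism at every level. By Lemma~\ref{lem:tame} and induction on $s$, the bimodule $C_*(\mathcal P_V)$ is tame whenever $V$ is a union of $s$ small sets. This includes $V=M^\circ$.

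For $\kk$, apply the same argument to the space of paths ending at $o$. That space contracts without increasing length.
\end{proof}

\subsection{An algebraic cut}

Now assume \eqref{eq:mono}, and write $H=\kk[x]/(x^{m+1})$, with $x$ in homological degree $-d$. The cochain algebra of $M$ is formal. To see this, divide the $1$-reduced cochains by an acyclic ideal containing everything of degree greater than $n$, and send $x$ to a representing cocycle. By Adams's theorem \cite{Ad}, the cobar construction on the dual of $H$ therefore maps to $A$ by a quasi-isomorphism of algebras.

The images $b_i\in A$ of its generators have degree $id-1$, and
\[
 \beta=\sum_{i=1}^m b_i\otimes x^i\in A\otimes H\quad\text{satisfies}\quad d\beta+\beta^2=0 .
\]
The homology of $A$ is the Ext algebra of $H$. It has a basis
\begin{equation}\label{eq:basis}
 y^r,\quad uy^r\qquad(r\ge0),\qquad |u|=d-1,\quad|y|=\nu .
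\end{equation}
Here $y=u^2$ if $m=1$, and $u^2=0$ otherwise. The degrees in \eqref{eq:basis} are distinct.

Let $P$ and $Q$ be two copies of $A\otimes H$, with the differentials
\[
 D\xi=d\xi-(-1)^{|\xi|}\xi\beta\quad\text{on }P,\qquad D\eta=d\eta+\beta\eta\quad\text{on }Q .
\]
They are complexes of modules over the graded commutative algebra $H$. Multiplication $P\otimes_HQ\to A\otimes H$ is a chain map for the untwisted differential on the target. Write $\int$ for the coefficient of $x^m$, and put
\[
 F=P\otimes_HQ\cong A\otimes H\otimes A .
\]
This is a finite $A$-bimodule with basis $x^m,\dots,x,1$. The pairing $\int hh'$ identifies $H$ with its dual. It thereby identifies $F$, up to a shift in degree, with the standard bimodule resolution of the cobar construction, extended to $A$. Hence
\[
 F\to A,\qquad \xi\otimes\eta\mapsto\textstyle\int\xi\eta,
\]
is a quasi-isomorphism. So is the induced map $Q=\kk\otimes_AF\to\kk$ of right modules. By Lemma~\ref{lem:tame} and Proposition~\ref{prop:smooth}, \emph{both maps are equivalences}.

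The second equivalence gives fillings in a fixed degree.

\begin{lemma}\label{lem:low}
For each $j$ there is $C_j$ such that every $j$-cycle in $A_a$ that bounds in $A$ bounds in $A_{a+C_j}$.
\end{lemma}
\begin{proof}
We prove by induction on $i$ that, for some $C$ depending on $i$, the map $H_i(A/A_a)\to H_i(A/A_{a+C})$ is zero for all $a>0$. The case $i=j+1$ gives the lemma, and the case $i<0$ is trivial.

The corresponding statement holds for $Q$ in every degree, since $Q$ is equivalent to $\kk$. The subcomplex $x^mA\subset Q$ is a copy of $A$. The quotient is an iterated extension of the complexes $x^lA$ with $l<m$. In the long exact sequence, degree $i$ of the copy $x^mA$ is preceded by degrees $i+1-(m-l)d\le i-1$ of the other copies. The inductive step follows from \eqref{eq:chase}.
\end{proof}

The first equivalence gives the cut. Let $z\in A_a$ be a cycle. Since $x^m\beta=0$, the element $x^m(z\otimes1-1\otimes z)$ is a cycle of $F$, and its image in $A$ is zero. We may therefore choose
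\begin{equation}\label{eq:hat}
 \hat z\in F_{a+C}\quad\text{with}\quad D\hat z=x^m(z\otimes1-1\otimes z).
\end{equation}
Let $\delta z$ be the image of $\hat z$ in $F/xF=A\otimes A$. It is a cycle of degree $|z|-n+1$ and lies in $(A\otimes A)_{a+C}$.

\begin{lemma}\label{lem:cut}
\leavevmode
\begin{enumerate}
\item Let $z\in A_a$ and $s\in A_b$ be cycles. Let $\theta$ be a cocycle that vanishes on $A_t$ and has degree less than both $|z|$ and $|s|$. Then, for a suitable sign,
\[
 s\cdot(\theta\otimes1)(\delta z)\;\pm\;(1\otimes\theta)(\delta s)\cdot z
\]
bounds in $A_{a+b-t+C}$.
\item If $s$ represents $y^r$ with $r\ge1$, then $(\varepsilon\otimes1)(\delta s)$ represents a nonzero multiple of $uy^{r-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Define $\Gamma\colon F\otimes F\to A\otimes A$ as follows. Pass to $P\otimes_HQ\otimes_HP\otimes_HQ$, exchange the two factors $Q$, multiply each $P$ with the $Q$ after it, and apply $\int$. Thus
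\[
 \Gamma(\xi\otimes\eta,\;\xi'\otimes\eta')=\pm\textstyle\int\xi\eta'\otimes\xi'\eta
\]
with the Koszul sign. Each step is a bounded chain map.

Write $\delta z=\sum z'\otimes z''$ and $\delta s=\sum s'\otimes s''$. By \eqref{eq:hat} and $x^{m+1}=0$, the boundary of $\Gamma(\hat s,\hat z)$ is
\[
 \sum\pm\,sz''\otimes z'+\sum\pm\,z''\otimes z's+\sum\pm\,s'\otimes zs''+\sum\pm\,s'z\otimes s''.
\]
The signs depend only on the degrees. Apply $1\otimes\theta$. The two middle sums vanish, because $z's$ and $zs''$ have degree greater than that of $\theta$. The outer sums give the two stated terms. Finally, $\Gamma(\hat s,\hat z)$ has level at most $a+b+C$, and $1\otimes\theta$ lowers the level by $t$.

(2) The image $\eta$ of $\hat s$ in $Q=\kk\otimes_AF$ satisfies $D\eta=-x^ms$. Write $\eta=\sum x^i\eta_i$. Then
\[
 \eta_0=(\varepsilon\otimes1)(\delta s),\qquad|\eta_i|=(r-1)\nu+(i+1)d-1.
\]
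If the first nonzero coefficient $\eta_i$ has $i<m$, it is a cycle. If it bounds, we can remove it by subtracting a boundary from $\eta$. For $1\le i\le m-1$ it always bounds, since \eqref{eq:basis} has no class in that degree. So if $\eta_0$ were a boundary, we could arrange $\eta=x^m\eta_m$. Then $s=\pm d\eta_m$, which is false. Hence $\eta_0$ is nonzero in homology, and it has the degree of $uy^{r-1}$.
\end{proof}

\subsection{Fillings in all degrees and the passage to free loops}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For a class $\xi\in H_*(A)$, let $c(\xi)$ be the infimum of the levels at which it is represented. Put $c_r=c(y^r)$ and $t_r=c(uy^{r-1})$.

\smallskip\noindent\emph{Comparing the two levels.} We claim that
\begin{equation}\label{eq:ct}
 c_r\le t_r+C .
\end{equation}
If $m=1$, this follows from $y^r=u\cdot uy^{r-1}$. If $m\ge2$, let $u^*\in H^{d-1}(\Omega)$ be dual to $u$. It has the lowest positive degree, so it is primitive, and cap product with it is a derivation. This derivation kills $y$, because $H_{n-1}(A)=0$. Hence it sends $uy^{r-1}$ to $y^{r-1}$. Cap products do not raise levels, so $c_r\le c_{r-1}+c_1\le t_r+c_1$.

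\smallskip\noindent\emph{Cutting and restoring.} Choose a cycle $s_r\in A_{c_r+1}$ representing $y^r$. The group containing $uy^{r-1}$ is one-dimensional and receives nothing from $A_{t_r}$. Its dual class therefore has a representative $\theta_r$ vanishing on $A_{t_r}$. The degree of $\theta_r$ is $r\nu-n+1<r\nu$.

By \eqref{eq:ct}, the $0$-cycle $(1\otimes\theta_r)(\delta s_r)$ lies in $A_C$. By Lemma~\ref{lem:cut}(2) its augmentation is nonzero. By Lemma~\ref{lem:low} it is homologous, at a level independent of $r$, to a nonzero multiple of $1$.

Let $z\in A_a$ be a cycle of degree $j\ge r\nu$, and put $z_r=(\theta_r\otimes1)(\delta z)$. Lemma~\ref{lem:cut}(1) and \eqref{eq:ct} give a scalar $\kappa\ne0$ such that
\begin{equation}\label{eq:restore}
 z_r\in A_{a-c_r+C},\qquad |z_r|=j-r\nu,\qquad z-\kappa\,s_rz_r\ \text{ bounds in }A_{a+C}.
\end{equation}

\smallskip\noindent\emph{Cycles that bound.} Suppose that $z$ bounds in $A$. If $j<\nu$, apply Lemma~\ref{lem:low}. Otherwise take $r=\lfloor j/\nu\rfloor$. Multiplication by $y^r$ is injective, so $z_r$ bounds in $A$. Its degree is less than $\nu$, so it bounds in $A_{a-c_r+C}$. Multiply this filling by $s_r$ and use \eqref{eq:restore}. It follows that $z$ bounds in $A_{a+C}$.

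\smallskip\noindent\emph{Cycles that survive.} Apply \eqref{eq:restore} to $z=s_{r+k}$. The cut represents a nonzero multiple of $y^k$. Together with concatenation this gives
\[
 c_r+c_k-C\le c_{r+k}\le c_r+c_k .
\]
Therefore $|c_r-r\mu|\le C$, where $\mu=\lim c_r/r\le c_1$. Also $c_{r+1}-C\le c(uy^r)\le c_r+c(u)$. We have $\mu>0$, because families of loops of bounded length can be deformed into a fixed finite-dimensional space of geodesic polygons. Thus $A$ is $\lambda$-linear with $\lambda=\mu/\nu$, and $\lambda\nu\le\ell_0$.

\smallskip\noindent\emph{Free loops.} As in \cite[Section~3]{CDZ1}, we use a finite cover. Filter $\Lambda$ by length. For a small set $V$, conjugation by the paths in the proof of Proposition~\ref{prop:smooth} gives a homotopy equivalence between $\Omega$ and $\ev^{-1}(V)$. Its maps and homotopies add bounded length. By Lemma~\ref{lem:linear} and the same Mayer--Vietoris induction, $C_*(\Lambda)$ is $\lambda$-linear.

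It remains to replace length by the square root of energy. We have $\Lambda_a\subset\{\ell<a\}$. By \cite[Section~2.5]{CDZ1}, applied in $\widehat M$, there is a homotopy through reparametrizations that does not increase energy and carries $\{\ell<a\}$ into $\Lambda_{a+1}$ for every $a$. It preserves images of loops, and hence preserves $\Lambda$. So the two filtrations are equivalent.
\end{proof}

\section{Morse theory inside a convex boundary}\label{sec:morse}

We record the standard facts that we need, and explain why the boundary does not affect them. Throughout this section, $M$ has finitely many prime closed geodesics up to orientation and phase, with lengths $\ell_1,\dots,\ell_s$.

Fix $a$, and choose an even integer $k$ with $a/\sqrt k<\delta_0$. Replacing arcs by short segments deforms $\Lambda_a$ onto the set $\{f<a^2\}$ in $(M^\circ)^k$, where
\[
 f(q_1,\dots,q_k)=k\sum_{i\in\Z/k}\operatorname{dist}(q_i,q_{i+1})^2 .
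\]
The deformation commutes with $\rho$ and with rotation by $1/k$.

The $i$th component of $-\nabla f$ is $2k(\exp_{q_i}^{-1}q_{i-1}+\exp_{q_i}^{-1}q_{i+1})$. By convexity it never points out of $M$. The negative gradient flow therefore preserves the compact set $M^k\cap\{f\le a^2\}$ and its interior. Its critical points with $f>0$ are the closed geodesics, which lie in the interior. So the usual deformation lemmas hold, and they have the following consequences \cite{GM,Ch}.

\begin{enumerate}
\item[(M1)] The inclusion $M^\circ\to\Lambda_a$ is a homotopy equivalence for small $a$. So is $\Lambda_a\to\Lambda_b$ when $[a,b]$ consists of regular levels.
\item[(M2)] Let $c$ be the only critical level between regular levels $a<b$. Then $H_*(\Lambda_b,\Lambda_a)$ is the direct sum of the critical groups $H_*(\Lambda_c\cup S,\Lambda_c)$, over the critical circles $S$ at level $c$. These pairs are invariant under rotation, so the same holds in $S^1$-equivariant homology and cohomology. Local coefficients are allowed.
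\item[(M3)] In the same situation, $\Lambda_b$ can be deformed $R$-equivariantly into the union of $\Lambda_a$ and any invariant neighbourhood of these circles.
\end{enumerate}
Reversal permutes the critical circles freely, since $\gamma(t)=\gamma(t_0-t)$ would force $\dot\gamma(t_0/2)=0$.

The critical groups depend only on the metric near the geodesic. Gromoll and Meyer \cite{GM} show that, on a slice transverse to the circle, those of all iterates are shifts of the homology groups of finitely many fixed finite pairs. Together with Bott's index estimates \cite{Bo}, this gives:

\begin{enumerate}
\item[(M4)] Each critical group has total dimension at most $C_0$, where $C_0$ depends neither on the iterate nor on the field. For large $j$, the sum of the dimensions of all critical groups in degree $j$ is bounded independently of $j$. The latter bound also holds for the $S^1$-equivariant critical groups over $\mathbb C$.
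\end{enumerate}
In particular, the Betti numbers of $\Lambda$ over any field are bounded in high degrees.

Finally, take $k$ divisible by $2p$ and apply the localization theorem \cite[Chapter~III]{tD} to the polygon space. For $K$, note that $U$ vanishes on every subgroup not containing $\tau$. We obtain:

\begin{enumerate}
\item[(M5)] At a finite level and for odd $p$, restriction to the fixed set of $C_p$ is an isomorphism on $H^*_{C_p}(\,\cdot\,;\F_p)[U^{-1}]$. Restriction to the fixed set of $\tau$ is an isomorphism on $H^*_K(\,\cdot\,;\F_2)[U^{-1}]$.
\end{enumerate}
Statement (M5) holds also for pairs, and after taking the product with a closed $K$-manifold. It does not use the finiteness assumption.

\section{Equivariant cohomology of the full loop space}\label{sec:global}

This section is independent of the metric. It provides the classes that are compared with finite levels in Section~\ref{sec:contra}.

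\subsection{Large odd primes}

For a vector space $V$ in characteristic different from two on which $\rho$ acts, let $\tr V\in\Z$ be the dimension of the $(+1)$-eigenspace minus that of the $(-1)$-eigenspace. For closed manifolds the next statement is \cite[Proposition~3.1]{CDZ2}.

\begin{proposition}\label{prop:odd}
Let $M$ be monogenic over $\Q$ with $n\ge4$, and let $\epsilon$ be the parity of $d-1$. For every sufficiently large prime $p$, the manifold $M$ is monogenic over $\F_p$, and:
\begin{enumerate}
\item the map $H^*_{S^1}(\Lambda,o;\F_p)\to H^*(\Lambda,o;\F_p)$ is onto in degrees of parity $\epsilon$;
\item $\tr H^j(\Lambda,o;\F_p)\ne\tr H^{j-1}(\Lambda,o;\F_p)$ for all $j$ in an infinite arithmetic progression of parity $\epsilon$ and difference $\nu$.
\end{enumerate}
\end{proposition}
\begin{proof}
The integral cohomology of $M$ is finitely generated, so \eqref{eq:mono} holds over $\F_p$ for large $p$. Assume also that $p\nmid2(m+1)$. By formality and Jones's theorem \cite{Jo}, $H^*(\Lambda;\kk)$ is the Hochschild homology of $\kk[x]/(x^{m+1})$ for $\kk=\Q$ and $\kk=\F_p$. The periodic complex computing it has differentials $0$ and $(m+1)x^m$ for even $d$, and zero differential for odd $d$. So the two sets of Betti numbers agree, and $H^*(\Lambda;\Z_{(p)})$ is torsion-free. In particular, the traces of $\rho$ over $\F_p$ and over $\Q$ agree.

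Over $\Q$ we use the Sullivan model of $\Lambda$ \cite{VS}, which has a generator $\bar\xi$ of degree $|\xi|-1$ for each generator $\xi$ of the model of $M$. The rotation operator $\Delta$ is the derivation $\xi\mapsto\bar\xi$ \cite{VB}, and $\rho$ changes the sign of each barred generator \cite{BFG}.

For odd $d$, the cohomology has the basis $\bar x^k,\ x\bar x^k$ with $k\ge0$, and $\Delta(x\bar x^k)=\bar x^{k+1}$. For even $d$, the model of $M$ has a second generator $z$ with $dz=x^{m+1}$, and $d\bar z=-(m+1)x^m\bar x$. The reduced cohomology has the basis
\[
 \alpha_{i,k}=x^i\bar z^k+k(m+1)x^{i-1}z\bar x\bar z^{k-1},\qquad\omega_{i,k}=x^{i-1}\bar x\bar z^k,
\]
where $1\le i\le m$ and $k\ge0$. The degrees are $id+k\nu$ and $id+k\nu-1$. Moreover $\Delta\alpha_{i,k}=(i+k(m+1))\,\omega_{i,k}$.

In both cases $\Delta$ vanishes in parity $\epsilon$ and is injective on reduced cohomology of the other parity. The same is then true over $\Z_{(p)}$. In the Serre spectral sequence for $H^*_{S^1}(\Lambda,o;\Z_{(p)})$ we have $d_2=U\Delta$, so the third page is concentrated in parity $\epsilon$. Every class of parity $\epsilon$ therefore lifts. Reduction modulo $p$ proves (1).

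For (2), take $j=k\nu$ if $d$ is odd, so that $d\ge5$. Take $j=d-1+k\nu$ if $d\ge4$ is even. In both cases $H^j$ is one-dimensional and $H^{j-1}=0$, for $k\ge1$. If $d=2$, then $m\ge2$; take $j=3+k\nu$. The two groups are spanned by $\omega_{2,k}$ and $\alpha_{1,k}$, on which $\rho$ acts with opposite signs.
\end{proof}

\subsection{The two-sphere and the three-sphere}

Here the coefficients are $\F_2$, and $n$ is $2$ or $3$. Put
\[
 \mathcal H=H_G^*(\Lambda S^n,S^n),\qquad B=H_R^*(\Lambda S^n,S^n).
\]
Evaluation is $R$-invariant, so the generator of $H^n(S^n)$ pulls back to a class $h\in H^n_R(\Lambda S^n)$. Let $Z_r$ be the sublevel set of the round metric just above the $r$-fold great circles, and let $Z_0=S^n$. We quote the following from \cite[Proposition~4.1, Theorem~5.1 and their proofs]{CDZ1}.

\begin{enumerate}
\item[(S1)] One has $w^nB=0$ and $B=W\oplus hW\oplus E$. Every class of $E$ lifts to $\mathcal H$, and every class of $W$ lifts to a $U$-torsion class of $\mathcal H$. The space $W$ is nonzero in degree $(2r-1)(n-1)$ for every odd $r$.
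\item[(S2)] Each local module $H_G^*(Z_r,Z_{r-1})$ injects into $H_G^*(Z_r,S^n)$. For even $r$, the class $U$ acts injectively on it. For odd $r$, it vanishes outside the degrees from $(2r-1)(n-1)$ to $(2r+1)(n-1)$.
\end{enumerate}

We shall replace the Borel construction for $R$ by a finite approximation, so that Theorem~\ref{thm:linear} applies to it directly. Let $G$ act on $S^N$ through the determinant, with reflections acting antipodally. The next proposition shows that (S1) survives this change.

\begin{proposition}\label{prop:sphere}
Let $N=10n$ and $Y=(\Lambda S^n,S^n)\times S^N$. There is a graded subspace $W'\subset H_R^*(Y)$, consisting of restrictions of $U$-torsion classes of $H_G^*(Y)$, such that
\[
 H_R^*(Y)=\operatorname{im}H_G^*(Y)+hW' .
\]
It is nonzero in an infinite arithmetic progression of degrees.
\end{proposition}
\begin{proof}
We first show that $w^{5n}\mathcal H=0$. Let $\mathcal K\subset\mathcal H$ be the kernel of restriction to the fixed set of $\tau$. By the Leray--Hirsch theorem, every $G$-pair satisfies
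\begin{equation}\label{eq:LH}
 H_K^*=H_G^*\oplus vH_G^* .
\end{equation}
The $K$-equivariant cohomology of the fixed pair is $B[v]$. Hence $w^n\mathcal H\subset\mathcal K$.

Let $\xi\in\mathcal K$ be homogeneous and nonzero, and let $r$ be least with $\xi|_{Z_r}\ne0$. This restriction lies in the $r$th local module, and it is $U$-torsion by (M5). By (S2), $r$ is odd, and the degree of $\xi$ is not a multiple of $4(n-1)$. Thus $\mathcal K$ vanishes in all degrees divisible by $4(n-1)$. It follows that $w^{4(n-1)}\mathcal K=0$ and $w^{5n}\mathcal H=0$.

For $k\ge5n$, the Euler class $w^{k+1}$ acts as zero. The Gysin sequence becomes
\[
 0\to\mathcal H^j\to H^j_G\bigl((\Lambda S^n,S^n)\times S^k\bigr)\to\mathcal H^{j-k}\to0 .
\]
Consider the push-forward along $S^{5n}\subset S^N$. It commutes with integration over the fibre, and it multiplies the left-hand term by $w^{5n}=0$. It therefore descends to a splitting of the sequence for $k=N$.

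The same construction applies to $R$. The splittings commute with $U$, with $h$, and with restriction from $G$ to $R$. So the groups of $Y$, with these operations, are two copies of $\mathcal H$ and $B$. Let $W'$ be the two copies of $W$.
\end{proof}

\section{The obstruction to finiteness}\label{sec:contra}

We now prove the theorem for monogenic manifolds with $n\ge4$, and for manifolds homotopy equivalent to $S^2$ or $S^3$. Throughout the section we assume, for a contradiction, that $M$ has finitely many prime closed geodesics.

\subsection{Comparing a level with its multiple}

Let $M$ be monogenic over $\F_p$, and use coefficients in $\F_p$. For $0<a\le\infty$ we consider two settings:
\begin{enumerate}
\item[(I)] $p$ is odd, $Y_a=(\Lambda_a,o)$, $\cA_a=H^*_{S^1}(Y_a)$ and $\cB_a=H^*(Y_a)$;
\item[(II)] $p=2$, $Y_a=(\Lambda_a,M^\circ)\times S^N$, $\cA_a=H^*_G(Y_a)$ and $\cB_a=H^*_R(Y_a)$.
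\end{enumerate}
Let $V_a$ be the image of $\cB_\infty$ in $\cB_a$.

The chains of $(\Lambda,o)$ and of $(\Lambda,M^\circ)$ are $\lambda$-linear by Theorem~\ref{thm:linear} and Lemma~\ref{lem:linear}. In setting (II), filter $S^N$ by equatorial spheres. The chains of $Y_a/R$ are then an iterated extension of $N+1$ shifted copies of those of $(\Lambda_a,M^\circ)$, so they too are $\lambda$-linear. In both settings, duality gives:
\begin{equation}\label{eq:res}
 \cB^j_\infty\to\cB^j_a\ \text{ is zero for }a\le\lambda j-C\ \text{ and injective for }a\ge\lambda j+C .
\end{equation}
By property (3), the dimension of $\cB_a/V_a$ is at most a constant times that of the critical groups in a range of levels of bounded width. By (M4),
\begin{equation}\label{eq:bounded}
 \dim(\cB_a/V_a)\le C\qquad\text{for all regular }a .
\end{equation}

There is a Gysin sequence
\begin{equation}\label{eq:gysin}
 0\to\cA_a^j/U\cA_a^{j-2}\to\cB_a^j\to\ker\bigl(U\colon\cA_a^{j-1}\to\cA_a^{j+1}\bigr)\to0 .
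\end{equation}
For finite regular $a$, the space $\cB_a$ is finite-dimensional. So $\cA_a$ is a finitely generated graded $\F_p[U]$-module. Any such module $\mathcal M$ satisfies
\begin{equation}\label{eq:pid}
 \dim\mathcal M/U\mathcal M=\rank\mathcal M+\dim\ker(U|\mathcal M).
\end{equation}

\begin{lemma}\label{lem:rank}
Let $pa$ be regular, so that $a$ is regular too. Let $L$ be the image of $\cA_\infty$ in $\cB_{pa}$, and put $t=\dim\ker(U|\cA_{pa})$. Then
\[
 \rank\cA_{pa}=\dim\cB_a,\qquad\dim L\le\dim V_a+t .
\]
In setting \textup{(I)}, both statements hold in each parity separately. The first also holds for pairs of sublevel sets.
\end{lemma}
\begin{proof}
Consider a pair on which $C_p$ acts trivially, and denote its two groups by $\cA$ and $\cB$. In setting (I), Leray--Hirsch gives $H^*_{C_p}=\cA\oplus e\cA$ for every $S^1$-pair, where $e$ generates $H^1(BC_p)$. Dividing by $e$ identifies $\cA$ naturally with $\cB[U]$. In setting (II), \eqref{eq:LH} gives $\cA\oplus v\cA=\cB[v]$, which is free over $\F_2[U]$ on $\cB\oplus v\cB$. In both settings $\rank\cA=\dim\cB$, and the same relation holds between the images of a restriction map of such pairs.

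By (M5), restriction from level $pa$ to the fixed set is an isomorphism after inverting $U$. This proves the first statement. It also shows that the image $\mathcal M$ of $\cA_\infty$ in $\cA_{pa}$ has rank at most $\dim V_a$. Since $L$ is a quotient of $\mathcal M/U\mathcal M$, the second statement follows from \eqref{eq:pid}.
\end{proof}

\begin{lemma}\label{lem:sat}
Let $T$ be a bounded, integer-valued, locally constant function on the regular levels. Suppose that $T(b)\ge T(b/p)+g(b)$ for every regular $b$, where $g\ge0$. Then there are arbitrarily long intervals on whose regular levels $g$ vanishes.
\end{lemma}
\begin{proof}
The maximum of $T$ is attained on an open interval $I$. For $k\ge1$ and regular $b\in p^kI$, we have $T(b)\ge T(b/p^k)+g(b)=\max T+g(b)$.
\end{proof}

\subsection{Traces of reversal}\label{sec:trace}

\begin{proposition}\label{prop:high}
If $M$ is monogenic over $\Q$ with $n\ge4$, then it has infinitely many prime closed geodesics.
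\end{proposition}
\begin{proof}
Represent a generator of $H_\nu(\Omega;\Z)$ modulo torsion by loops of length less than $\ell_0$. It is nonzero modulo every prime, so $\lambda\nu\le\ell_0$ over each field $\F_p$ for which $M$ is monogenic. Fix $p$ so large that Proposition~\ref{prop:odd} applies and
\begin{equation}\label{eq:p}
 \frac{4C_0}{p}\sum_{i=1}^s\frac1{\ell_i}<\frac1{\ell_0}.
\end{equation}
We use setting (I). Superscripts $\epsilon$ and $\bar\epsilon$ denote the parts of parity $\epsilon$ and of the opposite parity.

\smallskip\noindent\emph{Long intervals without torsion.} Put $T(a)=\dim(\cB_a^\epsilon/V_a^\epsilon)$. By \eqref{eq:gysin}, \eqref{eq:pid} and Lemma~\ref{lem:rank},
\[
 \dim\cB^\epsilon_{pa}=\dim\cB_a^\epsilon+t^\epsilon+t^{\bar\epsilon}.
\]
By Proposition~\ref{prop:odd}(1), we have $V^\epsilon_{pa}=L^\epsilon$, which has dimension at most $\dim V_a^\epsilon+t^\epsilon$. Hence $T(pa)\ge T(a)+t^{\bar\epsilon}$. By \eqref{eq:bounded} and Lemma~\ref{lem:sat}, there are arbitrarily long intervals $[a,b]$, with regular endpoints, such that $\cA^{\bar\epsilon}$ is free at every regular level of $[a,b]$.

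\smallskip\noindent\emph{The change at one critical level.} For a graded space $X$ with an action of $\rho$, write $[X]=\sum_j(\tr X^j)q^j$. Reversal anticommutes with $U$ and with the last map in \eqref{eq:gysin}. Therefore
\[
 [\cB]=(1+q^2)[\cA]-(q+q^2)[\ker U].
\]
Let $J$ be the part of parity $\epsilon$ of the polynomial $(1-q)[\cB]$. At the regular levels of $[a,b]$, the series $[\ker U]$ has parity $\epsilon$. So $J$ is the part of parity $\epsilon$ of $(1-q)(1+q^2)[\cA]$.

Let $c_-<c_+$ be regular levels in $[a,b]$ enclosing one critical level. Put $\mathcal E=H^*_{S^1}(\Lambda_{c_+},\Lambda_{c_-})$, and let $\mathcal I$ be its image in $\cA_{c_+}$. By (M2), reversal exchanges the summands of $\mathcal E$ in pairs, so $[\mathcal E]=0$. The long exact sequence gives
\[
 [\cA_{c_+}]-[\cA_{c_-}]=(1+q^{-1})[\mathcal I],\qquad\text{hence}\qquad J_{c_+}-J_{c_-}=q^{-1}(1-q^4)[\mathcal I^{\bar\epsilon}].
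\]
The module $\mathcal I^{\bar\epsilon}$ is a submodule of a free one, so it is free. Thus $(1+q^2)[\mathcal I^{\bar\epsilon}]=[\mathcal I^{\bar\epsilon}/U\mathcal I^{\bar\epsilon}]$. Write $\|\cdot\|$ for the sum of the absolute values of the coefficients. Using Lemma~\ref{lem:rank}, we get
\[
 \|J_{c_+}-J_{c_-}\|\le2\rank\mathcal E=2\dim H^*(\Lambda_{c_+/p},\Lambda_{c_-/p}).
\]
Each iterate of a prime closed geodesic gives two critical circles. Summing over the critical levels and using (M4),
\begin{equation}\label{eq:upper}
 \|J_b-J_a\|\le4C_0\sum_{i=1}^s\Bigl(1+\frac{b-a}{p\ell_i}\Bigr).
\end{equation}

\smallskip\noindent\emph{The global change.} By \eqref{eq:bounded}, replacing $\cB$ by $V$ in the definition of $J$ changes it by a bounded amount in norm. Take $j$ in the progression of Proposition~\ref{prop:odd}(2), with $a\le\lambda(j-1)-C$ and $b\ge\lambda j+C$. By \eqref{eq:res}, in degrees $j-1$ and $j$ we have $V_a=0$ and $V_b\cong\cB_\infty$. Each such $j$ contributes at least one to the norm. Consequently
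\[
 \|J_b-J_a\|\ge\frac{b-a}{\lambda\nu}-C\ge\frac{b-a}{\ell_0}-C .
\]
For large $b-a$ this contradicts \eqref{eq:p} and \eqref{eq:upper}.
\end{proof}

\subsection{Doubling}\label{sec:double}

\begin{proposition}\label{prop:low}
If $M$ is homotopy equivalent to $S^2$ or $S^3$, then it has infinitely many prime closed geodesics.
\end{proposition}
\begin{proof}
A smooth homotopy equivalence $M^\circ\to S^n$ induces a $G$-map of loop spaces that is a homotopy equivalence and commutes with evaluation. So Proposition~\ref{prop:sphere} applies to $M$. We use setting (II) with $N=10n$, and put $T(a)=\dim(\cB_a/V_a)$.

Let $2a$ be regular, and let $O$ be the image of $W'$ in $\cB_{2a}$. It lies in the image of the torsion submodule of $\cA_{2a}$, so $\dim O\le t$ by \eqref{eq:pid}. Also $V_{2a}=L+hO$. By \eqref{eq:gysin} and Lemma~\ref{lem:rank},
\[
 \dim\cB_{2a}=\dim\cB_a+2t,\qquad\dim V_{2a}\le\dim V_a+t+\dim hO .
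\]
Therefore $T(2a)\ge T(a)+\dim O-\dim hO$. By \eqref{eq:bounded} and Lemma~\ref{lem:sat}, there are arbitrarily long intervals at whose regular levels $h$ is injective on the image of $W'$.

The degrees of $W'$ contain an arithmetic progression. By \eqref{eq:res}, some homogeneous $\xi\in W'$ first becomes nonzero at a critical level $c$ inside one of these intervals. Choose regular levels $c_-<c<c_+$ close to $c$.

Let $\mathcal U$ be an invariant tubular neighbourhood of the critical circles at level $c$. Reversal permutes its components freely, so its Borel construction for $R$ is homotopy equivalent to a disjoint union of circles. As $|h|\ge2$, the class $h$ vanishes on $\mathcal U$. The class $\xi$ vanishes on $\Lambda_{c_-}$. Their product therefore vanishes on the union, and by (M3) it vanishes at level $c_+$. But $\xi$ is nonzero at that level, which contradicts the injectivity of $h$.
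\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to reduce to the two preceding propositions. We again assume that $M$ has finitely many prime closed geodesics. This property passes to finite covers, as does convexity of the boundary.

\subsection{Torsion in low rational dimension}

\begin{lemma}\label{lem:torsion}
Suppose that $M$ is simply connected and has the rational cohomology of a point, of $S^2$, or of $S^3$. Then $M$ is homotopy equivalent to that space.
\end{lemma}
\begin{proof}
Let $n\in\{0,2,3\}$ be the top degree of the rational cohomology. We first show, following \cite{DX}, that $\pi_2(M)=\pi_1(\Omega)=\pi_1(\Lambda)$ is torsion-free. We use the fact that a connected $H$-space has zero homology with coefficients in a nontrivial rank-one local system over a field; compare \cite{AFO}. Indeed, translation along a loop is a homotopy from the identity to itself, so its holonomy acts as $1$ on homology.

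\smallskip\noindent\emph{The cases $n=0,3$.} Here $\pi_2(M)$ is finite. Suppose that it is nonzero. The Borel construction of $\Lambda$ for $S^1$ has fundamental group $\pi_2(M)$, so it carries a nontrivial complex rank-one local system $\cL$. We have $H_*(\Omega;\cL)=0$. The Serre spectral sequences give $H^{S^1}_*(\Lambda;\cL)=0$, and hence
\[
 H_j^{S^1}(\Lambda,M^\circ;\cL)\cong H_{j-1}(M\times BS^1;\mathbb C).
\]
For a sequence of Betti numbers $\beta_j$, consider the mean $\lim_{k\to\infty}k^{-1}\sum_{j\le k}(-1)^j\beta_j$. For the groups just displayed it equals $-1/2$ if $n=0$, and $0$ if $n=3$.

With constant coefficients the mean is different. For $n=0$ the groups vanish, so it is $0$. For $n=3$ it is $1$: the relative equivariant cohomology has a basis consisting of the classes $\bar x^k$, $k\ge1$, and the coboundaries of the classes $xU^k$, $k\ge0$.

On the other hand, the circle of the $k$th iterate of a prime closed geodesic is null-homotopic in $\Lambda$. To see this, contract the geodesic to a point and take $k$th iterates. Its fundamental group maps onto that of its Borel construction. So $\cL$ is trivial on the Borel construction of a tubular neighbourhood of each critical circle. The equivariant critical groups for $\cL$ and for $\mathbb C$ therefore have the same dimensions. These are bounded in high degrees by (M4), so the Morse relations force the two means to agree. This is a contradiction.

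\smallskip\noindent\emph{The case $n=2$.} Write $\pi_2(M)=\Z\oplus\Theta$ with $\Theta$ finite, and suppose that a prime $p$ divides $|\Theta|$. Let $\bar\Lambda$ and $\bar\Omega$ be the infinite cyclic covers with fundamental group $\Theta$. There is a fibration $\bar\Omega\to\bar\Lambda\to M^\circ$ of spaces of finite type. The $H$-space $\bar\Omega$ has the rational homology of $\Omega S^3$. Hence the rational Betti numbers of $\bar\Lambda$ are $2$ in each positive even degree and $0$ in odd degrees.

Put $\beta_j=\dim H_j(\bar\Lambda;\F_p)$ and $\chi_k=\sum_{j\le2k}(-1)^j\beta_j$. The universal coefficient theorem gives $\chi_k\ge2k$. A character of $\Theta$ of order $p$ defines a local system over the discrete valuation ring $\Z_{(p)}[e^{2\pi i/p}]$. Its homology is torsion, and its reduction to the residue field is the constant system $\F_p$. The same theorem therefore gives $\chi_k\le\beta_{2k}$. So $\beta_{2k}\ge2k$.

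The generating deck transformation $\phi$ acts on $\bar\Omega$ by a translation, which is homotopic to the identity. By the Serre filtration, $(\phi-1)^{\dim M+1}=0$ on $H_*(\bar\Lambda;\F_p)$. The Wang sequence embeds the cokernel of $\phi-1$ in $H_*(\Lambda;\F_p)$. Thus $\dim H_{2k}(\Lambda;\F_p)\ge2k/(\dim M+1)$, contrary to (M4).

\smallskip\noindent\emph{Higher torsion.} We use two results on a finite simply connected complex $X$ and a prime $p$. Duan and Xie \cite[Theorem~1.4]{DX} prove that, if $\pi_2(X)$ is torsion-free and the mod $p$ Betti numbers of the free loop space grow at most polynomially, then so do those of the based loop space. F\'elix, Halperin and Thomas \cite{FHT1,FHT2,FHT3} prove that polynomial growth of the latter makes $H^*(X;\F_p)$ a Poincar\'e duality algebra. By (M4), both results apply to $M$, for every $p$.

Let $k$ be the top degree of $H^*(M;\F_p)$; clearly $k\ge n$. If $k>0$, duality and simple connectivity give $H^{k-1}(M;\F_p)=0$. Since also $H^{k+1}(M;\F_p)=0$, universal coefficients give $H^k(M;\Q)\ne0$. Hence $k=n\le3$. It follows that $M$ has the mod $p$ cohomology of a point or of $S^n$ for every $p$. The Hurewicz and Whitehead theorems finish the proof.
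\end{proof}

\subsection{The fundamental group}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $M$ has finitely many prime closed geodesics. We show that it is homotopy equivalent to a point or a circle.

\smallskip\noindent\emph{Finite fundamental group.} Suppose first that $M$ is simply connected. By (M4), the rational Betti numbers of $\Lambda$ are bounded. By \cite{VS}, the algebra $H^*(M;\Q)$ then has at most one generator. Proposition~\ref{prop:high} excludes top degree $n\ge4$. Lemma~\ref{lem:torsion} and Proposition~\ref{prop:low} exclude $n=2$ and $n=3$. So $n=0$, and $M$ is contractible by Lemma~\ref{lem:torsion}.

If $\pi_1(M)$ is finite, this shows that the universal cover is contractible. The fundamental group of a finite-dimensional aspherical complex is torsion-free, so $M$ itself is contractible.

\smallskip\noindent\emph{Infinite cyclic fundamental group.} We use the argument of Bangert and Hingston \cite{BH}. Let $t$ generate $\pi_1(M)$. Suppose that some $\pi_k(M)$ with $k\ge2$ is nonzero, and take $k$ minimal. This group is $H_k$ of the universal cover, so it is a finitely generated $\Z[t^{\pm1}]$-module. It therefore has a nonzero finite quotient module. Let $t^{r_0}$ act trivially on that quotient, and let $\alpha\in\pi_k(M)$ have nonzero image in it.

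For a positive multiple $r$ of $r_0$, let $\Lambda^r$ be the component of $t^r$, and let $\kappa_r$ be the least length in it. Choose a loop $\gamma_r$ at $o$ in the class $t^r$, of length at most $\kappa_r+C$. Represent $\alpha$ by a family $(\alpha_\sigma)_{\sigma\in S^{k-1}}$ of loops at $o$. In the homotopy sequence of the evaluation fibration, the kernel of $\pi_k(M)\cong\pi_{k-1}(\Omega)\to\pi_{k-1}(\Lambda^r)$ is $(1-t^r)\pi_k(M)$. So the family $\alpha_\sigma\gamma_r$ is essential in $\Lambda^r$. After reparametrization it lies in $\Lambda_{\kappa_r+C}$, with $C$ independent of $r$.

The critical levels in $\Lambda^r$ belong to $r$ times a fixed finite set. For large $r$, the only one in $[\kappa_r,\kappa_r+C]$ is therefore $\kappa_r$. The family can then be deformed into a single minimal circle, on which evaluation is injective on $\pi_1$. The evaluation of the original family is constant, so the resulting map into that circle is null-homotopic. This is a contradiction. Hence $M$ is aspherical, and is homotopy equivalent to a circle.

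\smallskip\noindent\emph{The general case.} Every nontrivial free homotopy class contains a closed geodesic. So $\pi_1(M)$ is the union of the conjugates of finitely many cyclic subgroups. Barnea, Camina, Ershov and Lewis \cite{BCEL} prove that an infinite residually finite group with this property is infinite cyclic or infinite dihedral. In the dihedral case, a double cover of $M$ would be aspherical by the preceding step. Then $M$ would be aspherical too, which is impossible because its fundamental group has torsion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Choose a regular value $c>\min f$ such that the Hessian of $f$ is positive definite on $\{f\ge c\}$. Then $M=\{f\le c\}$ is compact, with strictly convex boundary. Every critical point above $c$ is a nondegenerate minimum, so up to homotopy $X$ is obtained from $M$ by adding isolated points. Since $X$ is connected, there are none. Thus $M$ is a deformation retract of $X$, and Theorem~\ref{thm:main} applies to it.
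\end{proof}

\end{document}
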